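\documentclass[11pt,draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Non-Smooth Convex Optimization to High Accuracy with Subquadratic Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When each agent in a network has its own non-smooth term, proximal gradient methods converge only sublinearly. Cutting-plane methods converge linearly, but store about $M^2$ numbers in dimension $M$. Even for a single agent, it has been open whether quadratic memory is needed to avoid a polynomial dependence on the inverse accuracy. We show that it is not. We give a randomized algorithm that minimizes any bounded convex function on a ball to accuracy $\eps=M^{-p}$ with $O(M^{3/2}\log^6(M/\eps))$ bits of memory and $M^{O(\log(2+p))}$ function evaluations. Earlier methods with comparable memory need $M^{\Omega(p)}$ oracle calls. The algorithm never stores its preconditioner. It keeps about $\sqrt M$ random vectors and recomputes any entry of the preconditioner from the oracle when needed. In a network of $K$ agents, the memory per agent is $M+M^{3/2}/K$ up to logarithmic factors.
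\end{abstract}

\begin{IEEEkeywords}
Decentralized optimization, non-smooth optimization, oracle complexity, memory--query tradeoffs, preconditioning.
\end{IEEEkeywords}

\section{Introduction}
Let $K$ agents communicate over a connected undirected graph of diameter $D$. Agent $k$ holds a smooth cost $J_k$ and a non-smooth cost $R_k$ on $\R^M$, where $M\ge2$. Together they must solve
\begin{equation}\label{problem}
F^\star=\min_{\|w\|\le1}F(w),\qquad F(w)=\frac1K\sum_{k=1}^K\big(J_k(w)+R_k(w)\big).
\end{equation}

\begin{assumption}[Costs]\label{as:cost}
Each $J_k+R_k$ is convex, continuous and bounded by $1$ in absolute value on the unit ball. Agent $k$ can evaluate it.
\end{assumption}

An unconstrained problem takes this form after rescaling a ball that contains its solution. We use neither smoothness nor strong convexity, and the case $K=1$ is general black-box convex optimization.

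\subsection{Related Works}
For strongly convex $J_k$, Alghunaim, Ryu, Yuan and Sayed \cite{ARYS} proved that a family of proximal gradient methods converges linearly when all the $R_k$ coincide. Building on \cite{WS16}, they also showed that distinct $R_k$ can force order $\eps^{-1/2}$ iterations. Their hard instances have dimension growing with $1/\eps$, and they remark that faster rates depending on the dimension remain possible.

Cutting-plane methods do give such rates. However, they store a matrix, whereas the methods of \cite{ARYS} store a few vectors. Woodworth and Srebro \cite{WS19} posed the problem of what lies between these extremes. The subgradient method uses $O(M\log(1/\eps))$ bits and $O(\eps^{-2})$ calls. The recursive method of Blanchard, Zhang and Jaillet \cite{BZJalg} divides the quadratic memory by a factor $q$, at the price of a number of calls exponential in $q$. To our knowledge, for $\eps\ge 2^{-M^{o(1)}}$ every earlier method with $M^{2-\Omega(1)}$ bits needs $\eps^{-\Omega(1)}$ calls.

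The lower bounds of \cite{MSSV,BZJlow,CP} show that small memory forces $M^{1+\Omega(1)}$ calls. More is known for the feasibility problem with a separation oracle. There, Blanchard \cite{Bla} proved that $\eps^{-\Omega(1)}$ calls are necessary at high accuracy, for deterministic algorithms with $M^{2-\Omega(1)}$ bits and for randomized ones with $M^{5/4-\Omega(1)}$ bits. See \cite{YB} for further tradeoffs for that problem. These results suggest that a polynomial dependence on $1/\eps$ might be unavoidable for optimization as well.

\subsection{Contribution}
We show that it can be avoided. For accuracy $\eps=M^{-p}$, Theorem~\ref{th:main} gives an algorithm that uses
\[
O\big(M^{3/2}\log^6(M/\eps)\big)\ \text{bits}\qquad\text{and}\qquad M^{O(\log(2+p))}\ \text{function evaluations}.
\]
The exponent of $M$ thus drops from linear to logarithmic in $p$. For example, $\eps=\exp(-\log^{10}M)$ takes $M^{O(\log\log M)}$ evaluations. The count is quasi-polynomial, so we do not obtain linear convergence.

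The main step is Theorem~\ref{th:refine}, which rebuilds an ellipsoidal approximation of a convex body from about $\sqrt M$ random vectors. It rests on a dichotomy for the gradient of the gauge of the body. Some directions are revealed by gradient differences along the stored vectors. In the remaining directions, the gradient is locally linear to very high accuracy, with non-degenerate slope on average. That slope can be measured even with badly scaled perturbations.

Several tools come from elsewhere. Averaging over random subspaces is analyzed spectrally, as in \cite{KR}. Lemma~\ref{lem:linear} combines a pigeonhole argument like the one in correlation rounding \cite{RT} with self-correction as in linearity testing \cite{BLR}. Gradients are computed from values as in \cite{LSV}, and the outer loop is a centroid method in the manner of \cite{BV}.

\subsection{Notation}
We write $\|x\|_A^2=x\T Ax$, use $\preceq$ for the semidefinite order, and let $\|\cdot\|_F$ be the Frobenius norm. Throughout, $0<\eps\le1/2$ and
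\[
d=M+1,\qquad \ell=\lceil20\log_2(d/\eps)\rceil.
\]
The vectors $e_1,\dots,e_d$ are the standard basis, and $\xi$ is a standard Gaussian vector in $\R^d$. For a map $\Phi$ and a vector $z$, set
\[
\Delta_v\Phi(x)=\Phi(x+v)-\Phi(x),\qquad Z_s(x,v)=\frac{\Delta_{sv}\Phi(x)}s,\qquad \Theta(z)=\frac{zz\T}{1+\|z\|^2}.
\]

\section{Metric Refinement (MR)}\label{sec:mr}
\subsection{Memory Model and Implicit Matrices}
We use the model of \cite{MSSV,CP}. An algorithm carries a bounded number of bits from one oracle call to the next. It may read and reread a random string, which is not charged as memory.

A matrix is \emph{implicit} if there is a procedure that returns any requested entry. The procedure may use stored data, a fixed segment of the random string and oracle calls, so it returns the same value each time. Entries have $O(\ell)$ bits.

\begin{lemma}[\sc Implicit algebra]\label{lem:algebra}
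Let $A$ be an implicit symmetric $d\times d$ matrix. With $\mathrm{poly}(d,\ell)$ entry requests and $O(d\ell)$ extra bits, one can test whether $A\succ0$. If it is, one can also compute any entry of $A^{-1}$, or any vector of a fixed $A$-orthonormal basis, to $O(\ell)$ bits.
\end{lemma}
\begin{proof}See Appendix~\ref{app:algebra}.\end{proof}

\subsection{The Refinement Step}
Let $c$ be a large integer constant, and put
\begin{gather*}
m=\lceil\sqrt d\,\ell^3\rceil,\qquad \eta=d^{-c},\qquad r=\lceil\log_2(1/\eta)\rceil,\\
\eta_1=\eta^2,\qquad \eta_2=\eta_1^{10},\qquad n_0=\eta_2^{-2},\qquad n=\eta_2^{-20}.
\end{gather*}
In this section and the next, $m\le d$ and $d$ exceeds a constant depending on $c$.

The step has access to a convex function $\psi$ on $\R^d$ through a subgradient selection $\Phi$. It receives a matrix $A$ and a number $\lambda$. Its stored data are vectors $\xi_1,\dots,\xi_m$ and $d\times m$ matrices $\Xi_1,\dots,\Xi_r$.

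\begin{assumption}[Hidden coordinates]\label{as:hidden}
There are linear coordinates in which the following hold.
\begin{enumerate}
\item $\|\Phi\|\le1$ everywhere, and $\E\,\Phi(\xi)\Phi(\xi)\T\succeq d^{-8}I$.
\item $\lambda I\preceq A\preceq I$, where $2^{-\ell}\le\lambda\le n^{-24}$.
\item The stored data have independent standard Gaussian entries, independent of $A$.
\end{enumerate}
\end{assumption}

The algorithm does not know these coordinates. Its operations commute with linear changes of coordinates, so we may use them in the analysis. Note that $r\le\ell\le d$ and $\log_2n\le\ell$.

\medskip\noindent\textbf{Algorithm (MR).} Let $s_0$ be the largest power of two not exceeding $\lambda^3$, and let $\cS=\{s_0,2s_0,4s_0,\dots,1\}$. For $q\le r$, let $\mu_q$ be the law of $\Xi_qa+\zeta$ given $\Xi_q$. Here $a$ is uniform on the unit sphere of $\R^m$, and $\zeta\sim N(0,\lambda^3A^{-1})$ is independent of $a$.
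\begin{enumerate}
\item Draw independent points $x_{qji}\sim\mu_q$ for $q\le r$, $j\le m$ and $i\le n$. Define
\begin{equation}\label{B}
B=A+\sum_{q,j,i}\Big(\Phi(x_{qji})\Phi(x_{qji})\T+\sum_{s\in\cS}Z_s(x_{qji},\xi_j)Z_s(x_{qji},\xi_j)\T\Big).
\end{equation}
\item Let $b_1,\dots,b_d$ be a $B$-orthonormal basis. Draw new independent points $y_{qi}\sim\mu_q$ for $q\le r$ and $i\le n_0$. Define
\begin{equation}\label{H}
H=\frac1{rn_0\sqrt\lambda}\sum_{q,i}\sum_{l=1}^dZ_{s_0}(y_{qi},\sqrt\lambda\,b_l)\,(Bb_l)\T.
\end{equation}
\item Return the implicit matrix $A^+=n^{-3}\big(\tfrac12\sqrt\lambda\,(H+H\T)+2d^5B\big)$.
\end{enumerate}

\begin{remark}[\sc Cost of one step]\label{rem:cost}
The sample points are regenerated from the random string whenever they are needed. An entry of $A^+$ is obtained from a constant number of nested sums and uses of Lemma~\ref{lem:algebra}. It therefore costs $d^{O(1)}$ oracle calls, $d^{O(1)}$ requests for entries of $A$, and $O(d\ell)$ extra bits. We analyze MR with exact arithmetic and exact gradients. Appendix~\ref{app:precision} shows that function values and $O(\ell)$-bit numbers suffice.
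\end{remark}

\section{Contraction of the Condition Number}
We will often use the following bound, valid for fixed $x$ and $v$:
\begin{equation}\label{bv}
\E\|\Delta_v\Phi(x+\sigma\xi)\|\le\sqrt d\,\|v\|/\sigma.
\end{equation}
For smooth $\psi$, it follows from $\|\nabla^2\psi\,v\|\le\|v\|\tr\nabla^2\psi$ and the identity $\E\tr\nabla^2\psi(x+\sigma\xi)=\sigma^{-1}\E\,\xi\T\Phi(x+\sigma\xi)$. The general case follows by mollification.

\subsection{Averages over a Random Subspace}
Let $\Xi$ be one of the stored matrices and $\mu$ its sampling law. Given $\Xi$, let $\pi$ be the law of $\Xi a$, and let $\bar\mu$ be the law of $\sqrt{1-\eta_2^2}\,\Xi a+\eta_2\xi$. These two laws appear only in the analysis. Without conditioning on $\Xi$, the vector $\Xi a$ is standard Gaussian.

For an independent copy $a'$ of $a$, let $\omega_k=\E(a\T a')^k$. This is zero for odd $k$. For even $k\ge2$,
\begin{equation}\label{omega}
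\omega_k=\prod_{i=0}^{k/2-1}\frac{2i+1}{m+2i}\le\min\big\{(k/m)^{k/2},\,(31/k)^{16}\big\}.
\end{equation}
For the second bound, replace $m$ by $33$, so that the product telescopes. For a matrix-valued function $Y$ on Gaussian space, $Y_k$ denotes its Hermite component of degree $k$, and $\|Y\|_2^2=\E\|Y\|_F^2$.

\begin{lemma}[\sc Averaging]\label{lem:average}
(a) If $X$ is a function of $\Xi$ and $Y(x)=\E[X\mid\Xi a=x]$, then $\|Y_k\|_2^2\le\omega_k\E\|X\|_F^2$.

(b) If $\Gamma$ is a fixed function on $\R^d$ with $\|\Gamma\|_F\le1$, then its averages under $\pi$, $\mu$ and $\bar\mu$ differ by $O(\eta_2)$ in root mean square over $\Xi$.
\end{lemma}
\begin{proof}
Let $\mathcal T\Gamma(\Xi)=\E_a\Gamma(\Xi a)$. Given $a$ and $a'$, the vectors $\Xi a$ and $\Xi a'$ are standard Gaussian with correlation $a\T a'$. Hence $\mathcal T^*\mathcal T$ multiplies the component of degree $k$ by $\omega_k$. Since $Y=\mathcal T^*X$, this proves (a).

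Let $\rho=\sqrt{1-\eta_2^2}$ and $\mathcal P\Gamma(x)=\E\Gamma(\rho x+\eta_2\xi)$. By \eqref{omega},
\[
\|\mathcal T\Gamma-\mathcal T\mathcal P\Gamma\|_2^2=\sum_k\omega_k(1-\rho^k)^2\|\Gamma_k\|_2^2=O(\eta_2^4).
\]
This compares $\pi$ with $\bar\mu$. To compare $\mu$ with $\bar\mu$, apply the same bound to $\Gamma'(x)=\E\Gamma(x+\zeta)$. Then use $\|\mathcal P\Gamma'-\mathcal P\Gamma\|_F\le\E\|\zeta\|/\eta_2\le\lambda\sqrt d/\eta_2\le\eta_2$.
\end{proof}

\subsection{Coverage of All Directions}
The next lemma says that the gradients on the stored subspaces, together with their differences in fresh directions, span $\R^d$ robustly. Define
\[
S_t(\Xi)=t^{-3}\,\E_{x\sim\pi}\Phi(x)\Phi(x)\T+\E_{x\sim\pi,\,\xi}\,\Theta(Z_t(x,\xi)).
\]

\begin{lemma}[\sc Coverage]\label{lem:cover}
For each fixed $0<t\le\eta$, with probability at least $1-1/d$ we have $\sum_{q\le r}S_t(\Xi_q)\succeq\eta I$.
\end{lemma}
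\begin{proof}
Put $X_q=\eta\big(\eta I+\sum_{i\le q}S_t(\Xi_i)\big)^{-1}$ and $\phi_q=\E_\xi\,\Phi(\xi)\T X_q\Phi(\xi)$. We claim that
\begin{equation}\label{halve}
\E[\phi_q\mid\Xi_1,\dots,\Xi_{q-1}]\le\tfrac12\phi_{q-1}+O(d^3\eta^{1/8}).
\end{equation}
This suffices. Indeed, $\phi_0\le1$ and $\tr X_r\le d^8\phi_r$, so $\E\tr X_r\le1/(2d)$ for large $c$. Markov's inequality then gives $X_r\preceq I/2$ with the required probability.

To prove \eqref{halve}, condition on the earlier matrices. We have $0\preceq X_q\preceq X_{q-1}\preceq I$, so we may assume $\phi_{q-1}\ge\eta$. Let $Y(x)=\E[X_q\mid\Xi_qa=x]$. Since $\tr(X_qS_t(\Xi_q))\le d\eta$, a standard Gaussian $x$ satisfies
\begin{equation}\label{small}
\E\,\Phi(x)\T Y(x)\Phi(x)\le d\eta t^3,\qquad \E\tr\big(Y(x)\Theta(Z_t(x,\xi))\big)\le d\eta.
\end{equation}
Let $c_k=\E\,\Phi(x)\T Y_k(x)\Phi(x)$, which vanishes for odd $k$. The left side of \eqref{halve} is $c_0$.

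Put $\rho=(1+t^2)^{-1/2}$, $x_\pm=\rho(x\pm t\xi)$ and $U=\Phi(x)\T Y(x_+)\Phi(x)$. Then $\E U=\sum_k\rho^kc_k$, while $\sum_kc_k\ge0$. Subtracting $\rho^2\sum_kc_k$ from $\E U$ removes the term of degree two and gives
\begin{equation}\label{c0}
c_0\le\frac{\E U}{1-\rho^2}+\sum_{k\ge4}k|c_k|.
\end{equation}

\emph{The terms of degree at least four.} Let $\widetilde Y=X_{q-1}^{-1/2}YX_{q-1}^{-1/2}$ and $\varphi=\Phi\T X_{q-1}\Phi\in[0,1]$. Then $|c_k|\le\E\,\varphi\|\widetilde Y_k\|_F$. Lemma~\ref{lem:average}(a) gives $\|\widetilde Y_k\|_2\le\sqrt{d\omega_k}$.

By Gaussian hypercontractivity \cite{Jan}, for $b\ge2$ the $L^b$ norm of a Hilbert-valued Hermite polynomial of degree $k$ is at most $(b-1)^{k/2}$ times its $L^2$ norm. Take $b=\ln(1/\eta)\le\ell$. H\"older's inequality and $\phi_{q-1}\ge\eta$ give
\[
|c_k|\le e\,\phi_{q-1}\sqrt d\,(k\ell^2/m)^{k/4}.
\]
Since $m\ge\sqrt d\,\ell^3$, for any constant $k_0$ the terms with $4\le k\le k_0$ contribute $O(\phi_{q-1}/\ell)\le\phi_{q-1}/2$ to \eqref{c0}. For even $k_0$ and $k>k_0$, \eqref{omega} gives $|c_k|\le\sqrt{d\omega_k}=O(\sqrt d\,\omega_{k_0}^{1/4}k^{-4})$. These terms contribute at most $\eta$ if $k_0$ is large in terms of $c$.

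\emph{The term $\E U$.} We first bound $U$ in probability. The pair $(x,x_+)$ is exchangeable, and its law is within $O(t\sqrt d)$ in total variation of the law of $(x,x+t\xi)$. Up to this error, $U$ is distributed as
\[
\|\Phi(x+t\xi)\|_{Y(x)}^2\le2\|\Phi(x)\|_{Y(x)}^2+2t^2(1+\|Z\|^2)\tr\big(Y(x)\Theta(Z)\big),
\]
where $Z=Z_t(x,\xi)$. By \eqref{bv}, $\E\|Z\|\le d$. Together with \eqref{small} and Markov's inequality, this shows that $U\le6d^3\eta^{1/4}t^2$ outside an event of probability $4\eta^{1/4}$.

To control that event, use $Y\succeq0$ to write
\[
U\le2\|\Phi(x)\|_{Y(x)}^2+V,\qquad V=\|Y(x_+)+Y(x_-)-2Y(x)\|_F.
\]
With $\vartheta=\arctan t$,
\[
\E V^2=\sum_k\|Y_k\|_2^2\,(6+2\cos^k2\vartheta-8\cos^k\vartheta).
\]
If $N_k$ is a sum of $k$ independent signs, the last factor equals $4\E(1-\cos N_k\vartheta)^2\le3k^2t^4$. Hence $\E V^2=O(dt^4)$, by Lemma~\ref{lem:average}(a) and \eqref{omega}. Cauchy--Schwarz and \eqref{small} now give $\E U=O(d^3\eta^{1/8}t^2)$. Since $1-\rho^2\ge t^2/2$, inequality \eqref{c0} proves \eqref{halve}.
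\end{proof}

\subsection{Local Linearity}
A second difference of $\Phi$ can be written in terms of first differences in either of its two directions. The next lemma uses this to bound \emph{every} second difference by first differences in only $m$ random directions.

\begin{lemma}[\sc Second differences]\label{lem:linear}
Let $\mu$ be a probability measure that changes by at most $\delta$ in total variation under shifts of length at most $2ds$. Let $B_0\succ0$. Let $(\xi,C)$ be a random pair, with $C\succeq0$, such that
\begin{equation}\label{covered}
\mu\big\{x:\|Z_s(x,\xi)\|_{(B_0+C)^{-1}}>\kappa\big\}\le\delta
\end{equation}
with probability at least $0.99$. For independent copies $C_1,\dots,C_m$ of $C$, put $B_j=B_0+\sum_{i\le j}C_i$, and suppose $\E\log\det(B_0^{-1}B_m)\le\Lambda$. Then, with probability $1-O(\Lambda/m^2)$,
\[
\mu\big\{x:\|\Delta_v\Delta_{v'}\Phi(x)\|_{B_m^{-1}}>16\kappa s\big\}\le25\delta\qquad\text{for all }\|v\|,\|v'\|\le s/10.
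\]
\end{lemma}
\begin{proof}
Take two further independent pairs $(\xi,C)$ and $(\xi',C')$, and define
\[
\mathcal I_j=\log\frac{\det(B_j+C)\det(B_j+C')}{\det B_j\,\det(B_j+C+C')}.
\]
In coordinates where $B_j=I$, put $W=C(I+C)^{-1}$ and $W'=C'(I+C')^{-1}$. Then
\[
\mathcal I_j=-\log\det(I-WW')\ge\|W^{1/2}W'^{1/2}\|^2\ge0.
\]
Also $\|W+W'\|\le1+\|W^{1/2}W'^{1/2}\|$. Therefore $\mathcal I_j\le1/4$ implies
\begin{equation}\label{transversal}
(B_j+C)^{-1}+(B_j+C')^{-1}\succeq\tfrac12B_j^{-1}.
\end{equation}

The numbers $-\E\mathcal I_j$ are the second differences of the nondecreasing sequence $\E\log\det B_j$. Summation by parts gives $\sum_{j=0}^{m-2}(j+1)\E\mathcal I_j\le\Lambda$. So some fixed $j$ has $\E\mathcal I_j=O(\Lambda/m^2)$. With probability $1-O(\Lambda/m^2)$, the matrix $B_j$ is such that \eqref{transversal} has conditional probability at least $0.99$. Fix such an outcome.

Suppose that \eqref{transversal} holds, that both pairs satisfy \eqref{covered}, and that $\|\xi\|,\|\xi'\|\le d$. We have
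\[
s^{-1}\Delta_{s\xi}\Delta_{s\xi'}\Phi(x)=Z_s(x+s\xi',\xi)-Z_s(x,\xi)=Z_s(x+s\xi,\xi')-Z_s(x,\xi').
\]
Outside a set of $\mu$-measure $6\delta$, this vector has norm at most $2\kappa$ for both $(B_j+C)^{-1}$ and $(B_j+C')^{-1}$. By \eqref{transversal}, its $B_m^{-1}$-norm is then at most $4\kappa$. The set $G$ of pairs $(\xi,\xi')$ with norms at most $d$ that satisfy this conclusion has Gaussian measure at least $0.95$.

Now fix $v$ and $v'$. A shift of length at most $\sqrt2/10$ changes Gaussian measure by less than $0.06$. So there are $\xi,\xi'$ for which all four pairs in $\{\xi,\xi+v/s\}\times\{\xi',\xi'+v'/s\}$ lie in $G$. The lemma follows from
\[
\Delta_v\Delta_{v'}\Phi(x+s\xi+s\xi')=(\Delta_{s\xi+v}-\Delta_{s\xi})(\Delta_{s\xi'+v'}-\Delta_{s\xi'})\Phi(x)
\]
and one more shift of $\mu$.
\end{proof}

\subsection{The Contraction Theorem}
\begin{theorem}[\sc Contraction]\label{th:refine}
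Under Assumption~\ref{as:hidden}, with probability $1-O(1/\ell)$,
\[
2\lambda^{3/4}I\preceq A^+\preceq\tfrac12I.
\]
\end{theorem}
\begin{proof}
Write $\alpha\lesssim\beta$ for $\alpha\le d^{C}\beta$, where the absolute constant $C$ does not depend on $c$. Let $t$ be the largest power of two not exceeding $\eta_2^2$. Define
\[
\Gamma_{s,j}(x)=\Theta(Z_s(x,\xi_j)),\qquad \Gamma_s(x)=\E_\xi\,\Theta(Z_s(x,\xi)).
\]

\emph{Step 1: typical events.} With probability $1-O(1/d)$, the following hold for all $q$, $j$ and $s\in\cS$.
\begin{itemize}
\item[(E1)] $\|B\|\lesssim n^2$ and $\E_{x\sim\bar\mu_q,\xi}\|Z_s(x,\xi)\|\lesssim1$.
\item[(E2)] The averages of $\Gamma_{s,j}$ under $\pi_q$, $\mu_q$ and $\bar\mu_q$ differ by $\lesssim\eta_2$. The same holds for $\Gamma_s$.
\item[(E3)] Over the points $(x_{qji})_{i\le n}$, the sample mean of $\Gamma_{s,j}$ is within $\lesssim n^{-1/2}$ of its $\mu_q$-average, and that of $\Phi\Phi\T$ is within $\lesssim n^{-1/2}$ of its $\pi_q$-average. Over $(y_{qi})_{i\le n_0}$, the sample mean of $\Gamma_{s_0}$ is within $\lesssim\eta_2$ of its $\mu_q$-average.
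\item[(E4)] $\sum_qS_t(\Xi_q)\succeq\eta I$.
\end{itemize}
The first three follow from Markov's inequality and a union bound over $d^{O(1)}$ cases. For (E1) use \eqref{bv}, and for (E2) use Lemma~\ref{lem:average}(b). For (E3), the summands have Frobenius norm at most $1$, and \eqref{bv} compares the averages of $\Phi\Phi\T$ under $\mu_q$ and $\pi_q$. Event (E4) is Lemma~\ref{lem:cover}.

Below we apply Lemma~\ref{lem:linear} $O(\ell^2)$ times, conditionally on the matrices $\Xi_q$ and always with $\Lambda=O(d\ell)$. All these applications succeed except with probability $O(d\ell^3/m^2)=O(\ell^{-3})$.

\emph{Step 2: a linear model at the finest scale.} Let $s$ be the power of two in $[40d^2s_0,80d^2s_0)$. Apply Lemma~\ref{lem:linear} to $\mu_q$, with $B_0=A$ and
\[
C_j=\sum_{i\le n}Z_s(x_{qji},\xi_j)Z_s(x_{qji},\xi_j)\T.
\]
Among $n+1$ vectors, at most $2d$ have leverage above $1/2$ with respect to $A$ plus the sum of their outer products. By exchangeability and Markov's inequality, \eqref{covered} holds with $\kappa=1$ and $\delta=200d/n$. The shift condition holds because $\zeta$ has covariance at least $\lambda^3I$. Moreover $B_m\preceq B$.

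Put $g_y(v)=Z_{s_0}(y,v)$. Let $L_y$ be the matrix with columns $g_y(e_k)$, and let $E_y(v)=g_y(v)-L_yv$. By the lemma, for each fixed $v,v'$ of norm at most $4d^2$,
\[
\|E_y(v+v')-E_y(v)-E_y(v')\|_{B^{-1}}=O(d^2)
\]
except with probability $\lesssim1/n$ over $y\sim\mu_q$.

The map $E_y$ vanishes at $0$ and at each $e_k$. Following a lattice path gives $\|E_y(z)\|_{B^{-1}}=O(d^4)$ for a fixed integer vector $z$ with $\|z\|_1\le3d^2$. For $\|v\|\le d$, write $2v=z+v'$ with $z$ integral and $v'\in[0,1)^d$. Then $\|2E_y(v)-E_y(v')\|_{B^{-1}}=O(d^4)$. Repeat this $O(\ell)$ times, and bound the last remainder trivially by $2^{O(\ell)}$. We obtain, for each fixed $v$ with $\|v\|\le d$,
\begin{equation}\label{linear}
\|g_y(v)-L_yv\|_{B^{-1}}\le\kappa_0=O(d^4)
\end{equation}
except with probability $\lesssim1/n$.

Let $\theta=n^{-2}$. By \eqref{linear}, \eqref{bv} and Markov's inequality, every sampled point $y=y_{qi}$ has the following properties, except with total probability $\lesssim n_0/(n\eta_2)$.
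\begin{itemize}
\item[(P1)] $\|L_y\|\le n$, and \eqref{linear} holds at $v=\sqrt\lambda\,b_l$ for every $l$. These vectors have norm at most $1$ and are fixed before $y$ is drawn.
\item[(P2)] For all $v$ outside a set of Gaussian measure $\eta_2$, \eqref{linear} holds and $\|g_y(v\pm2\theta e_k)-g_y(v)\|\le2n\theta$ for every $k$.
\end{itemize}
Let $L$ be the average of the matrices $L_{y_{qi}}$. Since $\sum_lb_l(Bb_l)\T=I$, (P1) and \eqref{H} give
\begin{equation}\label{HL}
|u\T(H-L)u|\le d^5\lambda^{-1/2}\|u\|_B^2\qquad\text{for all }u.
\end{equation}

\emph{Step 3: convexity controls the rows of $L_y$.} For all $x,v,v'$,
\begin{equation}\label{convex}
v'{}\T\Delta_v\Phi(x)\le v\T\Delta_{2v}\Phi(x)+v'{}\T\Delta_{2v'}\Phi(x).
\end{equation}
To see this, let $f(v)=\psi(x+v)-\psi(x)-\Phi(x)\T v$, which is convex and nonnegative. The left side is at most $f(v+v')\le\frac12f(2v)+\frac12f(2v')$, and $f(2v)\le2v\T\Delta_{2v}\Phi(x)$.

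Fix a sampled point $y$, any unit vector $u$, and $e\in\{\pm e_k\}$. A shift of length at most $2$ turns a set of Gaussian measure $\eta_2$ into one of measure $O(\sqrt{\eta_2})$. So there is a $v$ such that $v$, $v+\theta e$ and $v+2u$ all avoid the exceptional set of (P2). Apply \eqref{convex} at $y+s_0v$ with increments $s_0\theta e$ and $s_0u$, and maximize over $e$. This gives
\begin{equation}\label{rows}
\theta\|L_y\T u\|_\infty\le2n\theta^2+2u\T L_yu+4\kappa_0\|u\|_B.
\end{equation}

\emph{Step 4: no direction is missed.} We claim that every unit vector $u$ with $\|u\|_B\le\theta^2$ satisfies
\begin{equation}\label{seen}
\frac1{rn_0}\sum_{q,i}\|L_{y_{qi}}\T u\|_\infty\ge\eta_2.
\end{equation}
Suppose that some such $u$ violates \eqref{seen}, and fix $q$. We have $u\T\Theta(z)u\le\min\{1,|u\T z|\}$. So (P2) shows that the sample mean of $u\T\Gamma_{s_0}u$ over the points $y_{qi}$ is $\lesssim\eta_2$. By (E2) and (E3), the same bound holds for its $\bar\mu_q$-average. Using (E1) and Markov's inequality,
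\begin{equation}\label{start}
|u\T Z_{s_0}(x,\xi)|\le\eta_1
\end{equation}
except with probability $\lesssim\eta_1$ over $x\sim\bar\mu_q$ and $\xi$.

We now carry \eqref{start} from scale $s_0$ up to scale $t$. For $t'\in\cS$ with $t'<t$, let $s$ be the power of two in $[10dt',20dt')$. Apply Lemma~\ref{lem:linear} to $\bar\mu_q$, with
\[
B_0=\eta_2I,\qquad C=\E_{x\sim\bar\mu_q}\Theta(Z_s(x,\xi)),
\]
using the stored directions $\xi_j$ for the copies $C_j$. This application does not depend on $u$. To check its hypotheses, write
\[
\|Z_s\|^2_{(B_0+C)^{-1}}=(1+\|Z_s\|^2)\tr\big((B_0+C)^{-1}\Theta(Z_s)\big).
\]
The trace has $\bar\mu_q$-average at most $d$. So (E1) gives \eqref{covered} with $\kappa=2\eta_1^{-2}$ and $\delta\lesssim\eta_1$. The shift condition holds because $2ds/\eta_2\lesssim\eta_2$.

By \eqref{B}, (E2) and (E3), the matrix $B_m$ of this application satisfies $\|u\|_{B_m}^2\lesssim\eta_2$. Therefore, for each $\xi$ with $\|\xi\|\le d$,
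\[
\big|u\T\big(Z_{2t'}(x,\xi)-Z_{t'}(x,\xi)\big)\big|=\frac{|u\T\Delta_{t'\xi}\Delta_{t'\xi}\Phi(x)|}{2t'}\lesssim\eta_1^{-2}\sqrt{\eta_2}=\eta_1^3
\]
except with probability $\lesssim\eta_1$ over $x$.

Add these bounds over the $O(\ell)$ scales and use \eqref{start}. It follows that the $\bar\mu_q$-average of $u\T\Gamma_tu$ is $\lesssim\eta_1$. By (E2), so is its $\pi_q$-average. Finally, \eqref{B} and (E3) give
\[
t^{-3}\,\E_{x\sim\pi_q}(u\T\Phi(x))^2\lesssim\eta_2^{-6}n^{-1/2}=\eta_2^4.
\]
Thus $\sum_qu\T S_t(\Xi_q)u\lesssim\eta_1=\eta^2$. For large $c$ this contradicts (E4), which proves \eqref{seen}.

\emph{Step 5: conclusion.} Let $u$ be a unit vector. By \eqref{HL},
\[
n^3\lambda^{-1/2}\,u\T A^+u\ge u\T Lu+d^5\lambda^{-1/2}\|u\|_B^2.
\]
If $\|u\|_B\le\theta^2$, then \eqref{rows} and \eqref{seen} give $u\T Lu\ge\theta\eta_2/4\ge2n^{-3}$. Otherwise, the right side is at least $-n+n^{12}\theta^4\ge1$. In both cases,
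\[
u\T A^+u\ge2n^{-6}\sqrt\lambda\ge2\lambda^{3/4}.
\]
In the other direction, \eqref{HL}, (P1) and (E1) give $\|A^+\|\le n^{-3}(n+3d^5\|B\|)\le1/2$.
\end{proof}

\section{Optimization with Subquadratic Memory}
We work with the caps of the epigraph,
\[
\cC_\tau=\{(w,z)\in\R^d:\ \|w\|\le1,\ F(w)\le z\le\tau\},
\]
and write $z(x)$ for the last coordinate of $x$. One evaluation of $F$ decides membership. Call $(o,A)$ a \emph{$Q$-rounding} of $\cC_\tau$ if
\[
\{x:\|x-o\|_A\le1\}\subseteq\cC_\tau\subseteq\{x:\|x-o\|_A\le Q\}.
\]
The pair $((0,3/2),4I)$ is a $6$-rounding of $\cC_2$. Shrinking $\cC_2$ toward its lowest point shows that, for $\tau\le2$, the cap $\cC_\tau$ contains a ball of radius $(\tau-F^\star)/6$.

\begin{lemma}[\sc Two subroutines]\label{lem:sub}
Let $\tau\le2$ and $\tau-F^\star\ge\eps/(18d)$. Suppose we have a $d^{O(1)}$-rounding $(o,A)$ of $\cC_\tau$, with $A$ implicit.

(a) With probability $1-(d\ell)^{-3}$, we can obtain an $8d$-rounding $(\bar o,P)$, with $P$ implicit.

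(b) Let $\psi$ be the gauge of $\cC_\tau-\bar o$, and let $d$ be large. With probability $0.8$, we can find $x_0$ such that $\psi(x_0+\cdot)$ satisfies item 1 of Assumption~\ref{as:hidden} in coordinates where $P=I$.

Computing $\bar o$, $x_0$ or an entry of $P$ takes $\mathrm{poly}(d,\ell)$ oracle calls and requests for entries of $A$, and $O(d\ell)$ extra bits.
\end{lemma}
\begin{proof}See Appendix~\ref{app:sub}.\end{proof}

\medskip\noindent\textbf{Algorithm (main loop).} Start with $\tau=2$, $o=(0,3/2)$ and $A=4I$. Repeat the following phase.
\begin{enumerate}
\item Obtain $(\bar o,P)$ from Lemma~\ref{lem:sub}(a).
\item If $\tau-z(\bar o)\le\eps/(9d)$, output the first $M$ coordinates of $\bar o$ and stop.
\item Obtain $x_0$ from Lemma~\ref{lem:sub}(b). Let $\lambda_j=2^{-\ell(3/4)^j}$, and let $J$ be the first index with $\lambda_J>n^{-24}$. Draw and store $J$ independent sets of MR data, with all vectors and columns distributed as $N(0,P^{-1})$.
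\item Put $A_0=I/9$. For $j<J$, let $A_{j+1}$ be the implicit output of MR on $\psi(x_0+\cdot)$, $A_j$, $\lambda_j$ and a new data set. If some $A_j$ is not positive definite, or if $\frac12n^{-24}P\prec A_J\prec2P$ fails, discard the data and return to step 3 with fresh randomness. Allow at most $\ell$ trials.
\item Set $o\leftarrow\bar o$, $A\leftarrow8n^{24}A_J$ and $\tau\leftarrow(\tau+z(\bar o))/2$. Keep the new data, together with $x_0$, $\bar o$ and the previous value of $\tau$. Erase the data of the previous phase.
\end{enumerate}
If $m>d$, or if $d$ is below the constant of Section~\ref{sec:mr}, skip steps 3 and 4 and store $A=4P$ explicitly in step 5.

\begin{theorem}[\sc Memory and oracle complexity]\label{th:main}
Let $F$ be convex and continuous on the unit ball of $\R^M$, with $|F|\le1$, and let $\eps=M^{-p}\le1/2$. With probability at least $2/3$, the algorithm returns $w$ with $F(w)-F^\star\le\eps$. It uses $O(M^{3/2}\log^6(M/\eps))$ bits of memory and $M^{O(\log(2+p))}$ evaluations of $F$.
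\end{theorem}
\begin{proof}
\emph{Progress.} Since $(\bar o,P)$ is an $8d$-rounding, $z(\bar o)-F^\star\le8d(\tau-z(\bar o))$. Hence
\[
\tau-F^\star\le9d\,(\tau-z(\bar o)).
\]
So the output of step 2 is $\eps$-optimal. If the algorithm continues, the gap $\tau-F^\star$ exceeds $\eps/(9d)$, and step 5 multiplies it by a factor in $[1/2,\,1-1/(18d)]$. Thus $O(d\ell)$ phases suffice, and we abort after that many.

\emph{The rounding is maintained.} The new cap lies in the old one and contains its half-size copy about $\bar o$. Step 4 ensures $4P\preceq A\preceq16n^{24}P$. So every phase starts with a $32dn^{12}$-rounding, and the quality does not deteriorate.

\emph{Success of a trial.} The cap contains a ball of radius $\eps/(54d)$ and lies in a ball of radius $3$. Hence $2^{-\ell}P\preceq A_0\preceq P$. Suppose Lemma~\ref{lem:sub}(b) succeeds. Each use of MR has its own data, so Theorem~\ref{th:refine} and Appendix~\ref{app:precision} apply inductively in coordinates where $P=I$. They give $\lambda_jP\preceq A_j\preceq P$ for all $j\le J$, except with probability $O(J/\ell)$. Here
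\[
J=O\big(1+\log(\ell/\log d)\big)=O(\log(2+p)).
\]
For large $d$, a trial therefore succeeds with probability at least $1/2$. A union bound over the phases gives the stated success probability.

\emph{Resources.} The procedure for the new matrix $A$ uses only the new data and the oracle. It does not refer to $P$ or to the previous $A$, so the depth of recursion does not grow from one phase to the next. By Remark~\ref{rem:cost}, an entry of $A$ costs $d^{O(J)}$ evaluations and $O((J+1)d\ell)$ working bits. Each phase makes $\mathrm{poly}(d,\ell)$ requests of this kind. Since $\ell\le M^{O(\log(2+p))}$, the bound on evaluations follows.

The data of at most two phases are stored at once. They consist of $O((J+1)rm)$ vectors with $O(\ell)$-bit entries, which is $O(d^{3/2}\ell^6)$ bits. When $A$ is stored explicitly, the memory is $O(d^2\ell)$. This is within the same bound, because then $\sqrt d=O(\ell^3)$.
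\end{proof}

\begin{corollary}[\sc Decentralized implementation]
Under Assumption~\ref{as:cost}, the agents can solve \eqref{problem} to accuracy $\eps=M^{-p}$, with probability at least $2/3$, in $D\cdot M^{O(\log(2+p))}$ communication rounds. Each message carries at most one vector. Apart from its links in a spanning tree, each agent stores $O\big((M+M^{3/2}/K)\log^6(MK/\eps)\big)$ bits.
\end{corollary}
\begin{proof}
The root of a breadth-first tree runs the algorithm. It evaluates $F$ in $2D$ rounds by broadcasting the query and summing the replies. The Gaussian vectors are generated one at a time and afterwards only read. They can therefore be spread evenly over the agents, and each can be written or fetched in $2D$ rounds. The number of fetches obeys the same bound as the number of evaluations. The remaining memory is $O((J+1)d\ell)$ bits.
\end{proof}

\begin{remark}[\sc Relation to lower bounds]
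The sublinear bound of \cite{ARYS} concerns dimensions that grow polynomially with $1/\eps$, that is, bounded $p$. Theorem~\ref{th:main} improves on earlier methods when $p$ is large. The bounds of \cite{Bla} concern separation oracles with no known interior point. Our algorithm starts from an interior point of the epigraph and uses the convexity of its gauge, in \eqref{bv} and \eqref{convex}.
\end{remark}

\section{Concluding Remarks}
Memory of order $M^{3/2}$, up to logarithmic factors, is enough to minimize an arbitrary non-smooth convex function with a quasi-polynomial number of evaluations. The constants in our exponents are very large, and the algorithm is not meant for practical use.

Two questions remain. The first is whether the count can be reduced to $\mathrm{poly}(M)\log(1/\eps)$, which would be linear convergence. Our extra factor in the exponent comes from nesting $O(\log(2+p))$ refinement steps. The second is whether the memory can be reduced further. Lemmas~\ref{lem:cover} and~\ref{lem:linear} both need $m^2$ to exceed $M$, and we do not know whether this threshold is inherent.

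\appendices
\section{Proof of Lemma~\ref{lem:algebra}}\label{app:algebra}
Scale $A$ to have integer entries. Each minor then has $O(d\ell)$ bits. Let $X$ be a square submatrix, and work modulo a prime larger than $d$ with $O(\log(d\ell))$ bits. The traces $\tr X^k$, $k\le d$, can be accumulated by multiplying one basis vector at a time by $X$, storing only two vectors. Newton's identities then give $\det X$ modulo the prime. Chinese remaindering over $O(d\ell)$ primes, taken one at a time, gives the minor exactly.

Positive definiteness is decided by the leading principal minors, and entries of inverses are ratios of minors. For the $k$th basis vector, take the last column of the inverse of the leading $k\times k$ block. Divide it by the square root of its last entry and pad it with zeros. \qed

\section{Proof of Lemma~\ref{lem:sub}}\label{app:sub}
Lemma~\ref{lem:algebra} lets us work in coordinates where $A=I$, or where $P=I$. For a $1$-Lipschitz function $\psi$, the gradient
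\[
\nabla\,\E\psi(x+\alpha\xi)=\alpha^{-1}\E\big[(\psi(x+\alpha\xi)-\psi(x))\,\xi\big]
\]
can be estimated to any inverse polynomial mean-square error. This takes polynomially many values and $O(1)$ stored vectors.

(a) Let $\psi$ be the gauge of $\cC_\tau-o$, so that $\|x\|/Q\le\psi(x)\le\|x\|$ with $Q=d^{O(1)}$. A vector $X$ with density proportional to $e^{-\psi}$ is a uniform point $U$ of $\cC_\tau-o$ multiplied by an independent Gamma$(d+1)$ variable. Hence
\[
\E X=(d+1)\E U,\qquad \E XX\T=(d+1)(d+2)\E UU\T.
\]
A centered convex body with identity covariance contains the unit ball and lies in the ball of radius $d+1$ \cite{KLS}. So it suffices to estimate these two moments to a small inverse polynomial error. We then take $\bar o$ to be the estimated centroid, and $P$ to be four times the inverse of the estimated covariance.

Let $V(x)=\E\psi(x+\alpha\xi)+\alpha\|x\|^2$, with $\alpha$ inverse polynomial. Since $0\le V-\psi\le\alpha(\sqrt d+\|x\|^2)$, the first two moments of the densities proportional to $e^{-V}$ and $e^{-\psi}$ differ by $\alpha\,d^{O(1)}$. The function $V$ is $\alpha_1$-strongly convex and $\alpha_2$-smooth, with $\alpha_1=2\alpha$ and $\alpha_2=\alpha^{-1}+2\alpha$.

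Consider the Langevin iteration $x\leftarrow x-h\nabla V(x)+\sqrt{2h}\,\xi$, with $h\le2/(\alpha_1+\alpha_2)$. By \cite[Theorem~1]{DK}, after $i$ steps its $2$-Wasserstein distance from the target is at most
\[
(1-\alpha_1h)^iW_0+1.65(\alpha_2/\alpha_1)\sqrt{hd},
\]
where $W_0$ is the initial distance. Starting from the origin, polynomially many steps give any inverse polynomial accuracy. The gradient step is nonexpansive, so errors from gradient estimation and rounding only add up.

Averaging over polynomially many independent runs gives both moments with the required probability. Each run stores $O(1)$ vectors and can be replayed from the random string. Thus the estimated covariance is implicit, and so is $P$, by Lemma~\ref{lem:algebra}.

(b) Now $\|x\|/(8d)\le\psi(x)\le\|x\|$. Put $\Psi(x)=\E\psi(x+\xi)+\frac12d^{-5}\|x\|^2$. Draw $y$ uniformly from the ball of radius $1/(16d)$, and let $x(y)$ minimize $\Psi(x)-y\T x$. Since $\Psi\ge\psi$ and $\Psi(0)\le\sqrt d$, we have $\|x(y)\|\le16d^{3/2}$. The divergence theorem gives
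\[
\E\tr\big(\nabla^2\Psi(x(y))^{-1}\big)=\E\operatorname{div}x(y)\le256d^{7/2}.
\]
So $\nabla^2\Psi(x(y))\succeq d^{-7/2}I/2560$ with probability at least $0.9$.

Gradient descent with estimated gradients finds $x_0$ within $d^{-5}$ of $x(y)$ in polynomially many steps, with probability at least $0.9$. The Hessian of $\Psi$ is $2$-Lipschitz. Hence, for large $d$ and every unit vector $u$,
\[
d^{-4}\le\E\big[(u\T\Phi(x_0+\xi))(u\T\xi)\big]\le\big(\E(u\T\Phi(x_0+\xi))^2\big)^{1/2}.
\]
This is the required bound. \qed

\section{Finite Precision}\label{app:precision}
The original and hidden coordinates are related by a linear map whose norm and inverse norm are $2^{O(\ell)}$. In particular, the gauges are $2^{O(\ell)}$-Lipschitz. Bisection along a ray therefore computes a gauge value to accuracy $2^{-b}$ with $O(b+\ell)$ evaluations of $F$. Queries and answers need only $O(b+\ell)$ bits per number, since rounding them amounts to moving the tested point slightly.

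We compute $\Phi$ by forward differences with step $2^{-b}$, using points and values accurate to $2^{-3b}$. This accuracy covers the rounding of the stored vectors and of the samples. By convexity, the $k$th exact difference quotient at $x$ lies between the $k$th entries of $\Phi(x)$ and $\Phi(x+2^{-b}e_k)$. Every point at which MR uses $\Phi$ is the sum of $\zeta$ and a vector independent of $\zeta$. So \eqref{bv} bounds the expected error of each gradient by $2^{O(\ell)-b}$.

The same bound then holds for $B$. It also holds for the basis of Appendix~\ref{app:algebra}, because the eigenvalues of $B$ lie between $2^{-O(\ell)}$ and $2^{O(\ell)}$. The error in this basis is fixed before the points $y_{qi}$ are drawn, so \eqref{bv} bounds its effect on $H$ as well.

Take $b$ to be a large constant multiple of $\ell$. By Markov's inequality, with probability $1-1/d$ the computed $A^+$ is within $2^{-\ell}$ of the exact one in the hidden coordinates. Theorem~\ref{th:refine} then gives $\lambda^{3/4}I\preceq A^+\preceq I$ for the computed matrix. The next use of MR treats this rounded matrix as its exact input, so errors do not accumulate. Numbers that overflow $O(\ell)$ bits are truncated, which keeps the resource bounds valid on failure events too.

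\end{document}
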